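\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
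\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Mixed Tate Motives and Chern Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14F42, 19E15, 11G55, 20J05}
\keywords{Mixed Tate motives, $K(\pi,1)$ conjecture, motivic cohomology, general linear groups, Chern classes, polylogarithms.}

\begin{document}

\begin{abstract}
The $K(\pi,1)$ conjecture predicts that the rational motivic cohomology of a field is computed by the $1$-minimal model of its motivic cochain algebra, and hence, granting Beilinson--Soul\'e vanishing, by extensions of mixed Tate motives. For every field, we prove that the comparison map is surjective in all degrees $n$ and weights $j$, and bijective if $n\leq 2$ or $n\geq j-4$. In particular it is bijective in all weights $j\leq 7$. The proof lifts the Euler class of the general linear groups to the $1$-minimal model, and then inverts the first Chern class so that the lift extends to algebraic $K$-theory. As applications, we show that Goncharov's freeness conjecture implies bijectivity in all weights, and we obtain a vanishing line for motivic cohomology modulo units. Injectivity in the range $3\leq n\leq j-5$ is not proved here.
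\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The rational motivic complexes of a field $F$ assemble into a commutative differential graded algebra with an extra grading by weight:
$$
A=\bigoplus_{j\geq 0}A_j,\qquad H^n(A_j)=H^n(F,\QQ(j)).
$$
Beilinson and Deligne expect $A$ to be the cochain algebra of a graded pro-nilpotent Lie algebra, whose representations are the mixed Tate motives over $F$. This expectation has two halves. The first says that $A$ needs no generators of degree $\leq 0$. It is the Beilinson--Soul\'e vanishing conjecture: $H^n(F,\QQ(j))=0$ for $n\leq 0<j$. The second says that $A$ needs no generators of degree $\geq 2$. It is the $K(\pi,1)$ conjecture of Bloch and Kriz \cite{BK}, in the part that goes beyond vanishing.

As Positselski has emphasized \cite{Po}, the second half makes sense without the first. There is an essentially unique map of algebras:
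\begin{equation}\label{eq:comparison}
\rho:B\rightarrow A,
\end{equation}
such that $B$ is built from generators of degree $\leq 1$, and $H^n(\rho)$ is bijective for $n\leq 1$ and injective for $n=2$. We call $B$ the \emph{$1$-minimal model} of $A$; see \S\ref{sec:minimal}.

\begin{question}\label{qn:main}
Is $\rho$ a quasi-isomorphism for every field $F$?
\end{question}

The answer is yes when $A$ has no cohomology above degree one. This covers finite fields and number fields, by the calculations of Quillen \cite{Qu} and Borel \cite{Bor}. For a general field no such calculation is available.

\subsubsection{Levine's work}
The meaning of Question~\ref{qn:main} is clearest when the category of mixed Tate motives exists.

\begin{theorem}[Levine \cite{Le1}]\label{thm:levine}
Suppose that $F$ satisfies Beilinson--Soul\'e vanishing. Then the triangulated category of rational Tate motives over $F$ has a $t$-structure whose heart $\MT(F)$ consists of the iterated extensions of the objects $\QQ(j)$. The natural map:
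\begin{equation}\label{eq:ext}
\Ext^n_{\MT(F)}(\QQ,\QQ(j))\rightarrow H^n(F,\QQ(j))
\end{equation}
is bijective for $n\leq 1$ and injective for $n=2$.
\end{theorem}

In this situation \eqref{eq:ext} identifies with $H^n(\rho_j)$, by work of Kriz--May \cite[Part IV]{KM} and Spitzweck; see \cite{Le3}.

\subsubsection{Polylogarithms and general linear groups}
What is known for general fields comes mostly from explicit polylogarithms. Suslin described weight two by means of the Bloch group \cite{Su1}. Goncharov proposed a description in all weights \cite{Go1} and wrote Chern classes in terms of configurations of vectors \cite{Go2}. Goncharov and Rudenko constructed maps from $K$-theory to the polylogarithmic complex of weight four \cite{GR}. Bolbachan treated the degree $n=j-1$ in characteristic zero \cite{Bol}.

Closest to this paper is the study of $\coprod_n B\GL_n(F)$ as an $E_\infty$-algebra. Galatius, Kupers and Randal-Williams found a vanishing line of slope two for its $E_\infty$-homology \cite{GKRW}, and this is our main input. Kupers, Rudenko and Sierra built a Lie coalgebra of polylogarithms from the first nonzero groups, and used it to describe the weight three part of $K_4(F)_\QQ$ \cite{KRS}.

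\subsubsection{Main results}
Our first theorem is the surjectivity half of Question~\ref{qn:main}.

\begin{theorem}\label{thm:1}
Let $F$ be any field. For all $n$ and $j$, the map $\rho$ induces a surjection:
$$
H^n(B_j)\rightarrow H^n(F,\QQ(j)).
$$
\end{theorem}

\begin{theorem}\label{thm:2}
The map of Theorem~\ref{thm:1} is bijective if $n\leq 2$ or $n\geq j-4$. In particular, $\rho$ is a quasi-isomorphism in all weights $j\leq 7$.
\end{theorem}

\begin{remark}
These results fall short of a full answer to Question~\ref{qn:main}. The first case they leave open is injectivity for $(n,j)=(3,8)$. They do not assume Beilinson--Soul\'e vanishing, and they say nothing about it.
\end{remark}

\subsubsection{Working modulo units}
Put $L=F^\times\otimes\QQ$, and let $\Lambda$ be the exterior algebra on $L$, with $L$ in degree one and weight one. Both $A$ and $B$ are $\Lambda$-algebras. We write:
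$$
\ol A=A\otimes_\Lambda\QQ,\qquad \ol B=B\otimes_\Lambda\QQ.
$$
Theorem~\ref{thm:2} rests on the following companion to Theorem~\ref{thm:1}.

\begin{theorem}\label{thm:3}
For every field $F$, the map $H^n(\ol B_j)\rightarrow H^n(\ol A_j)$ is surjective for all $n$ and $j$.
\end{theorem}

Thus any failure of the conjecture is visible in the cohomology of $\ol B$ in degrees $\geq 3$. The generators of $B$ of degree one form a graded Lie coalgebra $\Lc(F)$. Goncharov's freeness conjecture \cite{Go1} asserts that $\Lc_{\geq 2}(F)=\Lc(F)/\Lc_1(F)$ is cofree.

\begin{corollary}\label{cor:free}
If $\Lc_{\geq 2}(F)$ is cofree, or more generally if its Chevalley--Eilenberg complex has no cohomology in degrees $\geq 3$, then $\rho$ is a quasi-isomorphism.
\end{corollary}

\subsubsection{Organization}
Section~\ref{sec:prelim} characterizes $B$ by a unique lifting property and lists the facts about motivic cohomology that we use. In Section~\ref{sec:euler} we let $R$ be the algebra of chains on the groups $\GL_n(F)$. The Chern polynomial $V\mapsto\sum c_i(V)t^{n-i}$ is an algebra map $R\rightarrow A[t]$, and we lift it to $B[t]$. The lift is unique, so it commutes with twisting by lines. In Section~\ref{sec:invert} we invert $t$. The lift then extends over the group completion, and its logarithm gives maps:
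$$
\tau_{\geq 1}K(F)_\QQ\rightarrow\bigoplus_{j\geq 1}B_j[2j]\rightarrow\bigoplus_{j\geq 1}A_j[2j],
$$
whose composite is an equivalence. Section~\ref{sec:dilog} shows that products of dilogarithms vanish modulo units. The main theorems are proved in Section~\ref{sec:proofs}, and their consequences in Section~\ref{sec:applications}.

\subsubsection{Conventions}
\begin{itemize}
\item Complexes are complexes of $\QQ$-vector spaces, regarded as objects of the derived $\infty$-category. Tensor products are derived. Degrees are cohomological, except in the notation $\pi_m$ and $\tau_{\geq 1}$ for spectra. A complex \emph{lies in degrees $\geq a$} if its cohomology does.
\item A graded complex is a family $M=(M_j)_{j\in\ZZ}$, and $j$ is called the weight. An \emph{algebra} is a commutative algebra in graded complexes. It is \emph{connected} if $C_j=0$ for $j<0$ and $C_0=\QQ$.
\item The shear $(M_j)\mapsto(M_j[2j])$ is a symmetric monoidal equivalence. We use it without comment.
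\item For a finite field $A=\QQ$, and a purely inseparable extension does not change $A$. We therefore assume that $F$ is infinite and perfect. Its prime field is $k_0$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The $1$-minimal model}\label{sec:minimal}

\subsubsection{}
Every map $C\rightarrow D$ of connected algebras has a minimal model:
$$
D\simeq (C\otimes\Sym(V),d).
$$
Here $V$ is a bigraded vector space in positive weights, and $d(V_j)$ lies in the subalgebra generated by $C$ and $V_{<j}$. The space $V$ is the cohomology of the derived indecomposables of $D$ relative to $C$. Thus $D$ is obtained from $C$ by successive pushouts along the maps $\Sym(V_j[-1])\rightarrow\QQ$.

\begin{definition}
A map of connected algebras is \emph{low} if $V$ lies in degrees $\leq 1$. It is \emph{high} if its fiber lies in degrees $\geq 3$.
\end{definition}

\begin{lemma}\label{lem:lift}
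Consider a commutative square of connected algebras:
$$
\xymatrix{C\ar[r]\ar[d]_f & C'\ar[d]^g\\ D\ar[r]\ar@{-->}[ur] & D'}
$$
with $f$ low and $g$ high. Then the space of lifts is contractible. If a grouplike monoid $P$ in spaces acts on the square, then the space of $P$-equivariant lifts is contractible as well.
\end{lemma}
\begin{proof}
The first assertion is stable under pushouts and sequential compositions in $f$. So we may take $f$ to be $\Sym(W)\rightarrow\QQ$, with $W$ in degrees $\leq 2$. The square is then a point of $\Maps(W,\fib(g))$, and a lift is a path from this point to zero. Since $\fib(g)$ lies in degrees $\geq 3$, this mapping space is contractible. The space of equivariant lifts is the space of homotopy fixed points of $P$ on the space of lifts.
\end{proof}

\begin{lemma}\label{lem:factor}
The unit of a connected algebra $A$ factors, essentially uniquely, as a low map $\QQ\rightarrow B$ followed by a high map $\rho:B\rightarrow A$.
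\end{lemma}
\begin{proof}
Start with $B^{(0)}=\QQ$. Given $B^{(j-1)}\rightarrow A$, let $W$ be the truncation to degrees $\leq 2$ of $\fib(B^{(j-1)}_j\rightarrow A_j)$, and put $B^{(j)}=B^{(j-1)}\otimes_{\Sym(W)}\QQ$. This does not change weights $<j$. In weight $j$ it replaces the fiber by its truncation to degrees $\geq 3$. Let $B$ be the colimit. Uniqueness follows from Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Motivic cochains}\label{sec:facts}
For a connected scheme $U$, essentially smooth over a perfect field, we put $A(U)_j=R\Gamma(U,\QQ(j))$. This is a connected algebra, and $A=A(\Spec F)$. We freely use homotopy invariance, the projective bundle formula, Thom isomorphisms and Gysin sequences \cite{MVW,CD}. We also need the following facts.
\begin{enumerate}
\item[(M1)] The group $H^n(U,\QQ(1))$ is $\Oc(U)^\times_\QQ$ for $n=1$, is $\Pic(U)_\QQ$ for $n=2$, and is zero otherwise \cite{MVW}.
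\item[(M2)] Let $U$ be semilocal with infinite residue fields. Then $H^n(U,\QQ(j))=0$ for $n>j$ \cite{MVW}. Moreover, $H^2(U,\QQ(2))=K_2(U)_\QQ$ is the quotient of $\bigwedge^2\Oc(U)^\times_\QQ$ by the elements $f\wedge(1-f)$ with $f$ and $1-f$ units \cite{vdK}.
\item[(M3)] For $m\geq 1$, the Chern classes give an isomorphism \cite{Bl,Ri,CD}:
$$
(c_j)_{j\geq1}:K_m(F)_\QQ\xrightarrow{\ \cong\ }\bigoplus_{j\geq 1}H^{2j-m}(F,\QQ(j)).
$$
Indeed, on $K_m$ we have $c_j=(-1)^{j-1}(j-1)!\,\mathrm{ch}_j$.
\item[(M4)] For $j\geq 1$, the group $H^n(k_0,\QQ(j))$ vanishes unless $n=1$ and $j$ is odd \cite{Bor,Qu}.
\item[(M5)] Let $\widehat\Delta^m$ be the semilocalization of the algebraic simplex $\Delta^m_F$ at its vertices. For $j\geq 1$, the simplicial object $A(\widehat\Delta^\bullet)_j$ has zero geometric realization. This is Suslin's rational contractibility \cite{Su2}. Equivalently, the realization computes the zeroth slice of $\QQ(j)$ \cite{Le2}, which vanishes.
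\end{enumerate}

\subsection{Killing the units}\label{sec:units}
From now on $\rho:B\rightarrow A$ is the $1$-minimal model of $A=A(\Spec F)$, and:
$$
N=\fib(\rho).
$$
Since $A_1=L[-1]$, the map $\rho$ is an equivalence in weight one. Hence $\Lambda=\Sym(A_1)$ maps to $B$. For a graded $\Lambda$-module $M$ we put $\ol M=M\otimes_\Lambda\QQ$.

\begin{lemma}\label{lem:filtrations}
Let $M$ be a graded $\Lambda$-module in nonnegative weights.
\begin{enumerate}
\item $\ol M_j$ has a finite filtration with graded pieces $M_{j-k}\otimes\Sym^kL$, for $k\geq0$.
\item $M_j$ has a finite filtration with graded pieces $\ol M_{j-k}\otimes\bigwedge^kL\,[-k]$, for $k\geq0$.
\end{enumerate}
In particular, $\ol N$ lies in degrees $\geq 3$ and $\ol\QQ$ lies in degree $0$.
\end{lemma}
\begin{proof}
For (1), use the Koszul resolution $\Lambda\otimes\Sym(L)$ of $\QQ$. For (2), write $M=M\otimes_\Lambda\Lambda$ and filter $\Lambda$ by weight.
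\end{proof}

\subsubsection{}\label{sec:Bbar}
If $(\Sym(V),d)$ is the minimal model of $B$, then $V_1=L[-1]$ and:
$$
\ol B\simeq(\Sym(V_{\geq 2}),d).
$$
Thus $\ol B$ is freely generated by elements of weight $\geq 2$ and degree $\leq 1$, and its differential is decomposable.

\section{The Euler class of the general linear groups}\label{sec:euler}

\subsubsection{}
Let $\Vect_n(U)$ be the groupoid of vector bundles of rank $n$ on $U$. Direct sum makes $\Vect_\bullet(U)$ a graded commutative monoid in spaces. We define a connected algebra $R$ by:
$$
R_n=C_*(\Vect_n(F);\QQ)[-2n].
$$
So $H_d(\GL_n(F);\QQ)$ sits in weight $n$ and degree $2n-d$.

\begin{theorem}[Galatius--Kupers--Randal-Williams {\cite[Theorem B]{GKRW}}]\label{thm:gkrw}
Let $F$ be an infinite field. The $E_\infty$-homology of $\coprod_{n\geq1}B\GL_n(F)$ in rank $n$ and homological degree $d$ vanishes for $d<2n-2$. For $d=2n-2$ and $n\geq 2$ it is a torsion group.
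\end{theorem}

\begin{corollary}\label{cor:low}
The map $\Sym(R_1)\rightarrow R$ is low.
\end{corollary}
\begin{proof}
Rational $E_\infty$-homology is the homology of the derived indecomposables. The relative indecomposables vanish in weight one. In weight $n\geq 2$ they occur only for $d\geq 2n-1$, that is, in degrees $2n-d\leq 1$.
\end{proof}

\subsubsection{}
Let $P=\Vect_1(F)\simeq BF^\times$, a connected commutative group in spaces under tensor product. It acts on $\Vect_\bullet(F)$ by twisting, and hence on the algebra $R$. It also acts by translation on the stack $\mathcal{P}ic=\Vect_1$ on smooth $F$-schemes. By the projective bundle formula:
$$
\bigoplus_j R\Gamma(\mathcal{P}ic,\QQ(j))=A[t],
$$
where $t$ is the first Chern class, of weight $1$ and degree $2$. So $P$ acts on $A[t]$, and the map $A\rightarrow A[t]$ is equivariant for the trivial action on $A$.

\begin{proposition}\label{prop:euler}
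There is a $P$-equivariant map of algebras $e:R\rightarrow A[t]$ whose component of weight $n$ is the class $\sum_{i=0}^n c_i\,t^{n-i}$ on $B\GL_n(F)$.
\end{proposition}
\begin{proof}
Let $\Th_n\in\DM(F,\QQ)$ be the Thom motive of the universal bundle on the stack $\Vect_n$. The $\Th_n$ form a graded commutative algebra, and the zero sections form an algebra map $M(\Vect_\bullet)\rightarrow\Th_\bullet$; see \cite[\S16]{BH}. For $n=n_1+\cdots+n_r$, the Thom isomorphism gives:
$$
\Maps(\Th_{n_1}\otimes\cdots\otimes\Th_{n_r},\QQ(n)[2n])\simeq\Maps\Big(M\big(\textstyle\prod_i\Vect_{n_i}\big),\QQ\Big)\simeq\QQ.
$$
These spaces are discrete, and Thom classes are multiplicative. Hence the Thom classes refine uniquely to a map of graded commutative algebras. Restricting to the zero sections, we see that the top Chern class is a map of graded commutative monoids:
$$
\Vect_n(U)\rightarrow\Omega^\infty R\Gamma(U,\QQ(n)[2n]),
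$$
which is natural in the smooth scheme $U$, and therefore in any presheaf $U$.

Take $U=\mathcal{P}ic$. By naturality the resulting map is $P$-equivariant. Precompose it with the functor $\Vect_\bullet(F)\rightarrow\Vect_\bullet(\mathcal{P}ic)$ which tensors a vector space with the universal line bundle. This functor is symmetric monoidal for direct sum and is $P$-equivariant. The adjoint of the composite is $e$. The formula for its components is the usual formula for the top Chern class of a twist.
\end{proof}

\subsubsection{}
We now let $P$ act on $B[t]$. Let $E=R\Gamma(\mathcal{P}ic,\QQ(1))$ be the weight one part of $A[t]$. There is a $P$-equivariant cofiber sequence:
\begin{equation}\label{eq:E}
A_1\rightarrow E\rightarrow\QQ[-2].
\end{equation}
The action on $\QQ[-2]$ is trivial, because $P$ is connected and the automorphism space of $\QQ[-2]$ is discrete. The algebra $\Sym(E)$ is a $P$-equivariant $\Lambda$-algebra, with underlying algebra $\Lambda[t]$. The natural map:
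$$
A\otimes_\Lambda\Sym(E)\rightarrow A[t]
$$
is an equivariant equivalence. We define $B[t]=B\otimes_\Lambda\Sym(E)$, with $P$ acting trivially on $B$.

\begin{proposition}\label{prop:lift}
The map $e$ lifts to a $P$-equivariant map of algebras $\widetilde e:R\rightarrow B[t]$.
\end{proposition}
\begin{proof}
The fiber of $B[t]\rightarrow A[t]$ is $\bigoplus_{k\geq0}N\,t^k$. Since $t$ has degree $2$, it lies in degrees $\geq 3$. So this map is high. It is an equivalence in weight one, so $e_1$ lifts equivariantly. This gives an equivariant square:
$$
\xymatrix{\Sym(R_1)\ar[r]\ar[d] & B[t]\ar[d]\\ R\ar[r]^-{e} & A[t].}
$$
Apply Corollary~\ref{cor:low} and Lemma~\ref{lem:lift}.
\end{proof}

\section{Inverting the first Chern class}\label{sec:invert}

\subsubsection{}
The group $P$ is connected, so it fixes the cohomology class $t$. By the universal property of localization, its action extends to the $\Lambda$-algebra:
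$$
T=\Sym(E)[t^{-1}].
$$
For a graded $\Lambda$-module $M$, regarded with the trivial action, we put:
$$
\Phi(M)=(M\otimes_\Lambda T)_0.
$$
This is a complex with an action of $P$. Its underlying complex is $\bigoplus_jM_j\,t^{-j}=\bigoplus_jM_j[2j]$. The functor $\Phi$ is exact and preserves colimits. We write $A^+$ and $B^+$ for the parts of $A$ and $B$ of positive weight.

\begin{proposition}\label{prop:section}
The map $\Phi(B^+)\rightarrow\Phi(A^+)$ has a $P$-equivariant section.
\end{proposition}
\begin{proof}
Put $C=B\otimes_\Lambda T$, so that $C_0=\Phi(B)$. The map $\widetilde e$ gives an equivariant map of commutative monoids:
$$
\coprod_{n\geq0}\Vect_n(F)\rightarrow\coprod_{n\in\ZZ}\Omega^\infty(C_n[2n]),
$$
where the target is a monoid under multiplication. On components it sends $F^n$ to $t^n$, which is a unit. Hence it factors equivariantly through the group completion of the source, which is the $K$-theory space of $F$. Passing to identity components, we obtain an equivariant map of spectra:
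$$
\tau_{\geq1}K(F)\rightarrow\tau_{\geq1}\mathrm{gl}_1(C_0).
$$
For a rational $E_\infty$-ring $S$, the logarithm is a natural equivalence $\tau_{\geq1}\mathrm{gl}_1(S)\simeq\tau_{\geq1}S$ which induces the standard identification on homotopy groups; see \cite[\S2]{Re}. So we get an equivariant map $\tau_{\geq1}K(F)_\QQ\rightarrow\Phi(B)$. The space of equivariant maps from its source to $\Phi(\QQ)=\QQ$ is contractible. Therefore it lifts to:
$$
c:\tau_{\geq1}K(F)_\QQ\rightarrow\Phi(B^+).
$$

The composite of $c$ with $\Phi(B^+)\rightarrow\Phi(A^+)$ is the result of the same construction applied to $e$. By Proposition~\ref{prop:euler}, its effect on $\pi_m$ for $m\geq1$ is:
$$
x\mapsto\sum_{j\geq1}c_j(x)\,t^{-j}.
$$
This is bijective by (M3). By (M2) we have $\pi_m\Phi(A^+)=0$ for $m\leq 0$. So the composite is an equivalence, and $c$ provides the section.
\end{proof}

\begin{remark}
In topology, the fact that the total Chern class is an infinite loop map is due to Boyer, Lawson, Lima-Filho, Mann and Michelsohn \cite{BLLMM}. The point of the construction above is that the lift to $B$ is made before $t$ is inverted. Afterwards the fiber is $N[t^{\pm1}]$, and Lemma~\ref{lem:lift} no longer applies.
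\end{remark}

\subsubsection{}
Next we identify the homotopy orbits of $\Phi$. By \eqref{eq:E}, the algebra $T\otimes_\Lambda\QQ$ is $\QQ[t^{\pm1}]$ with the trivial action. So the map $T\rightarrow T\otimes_\Lambda\QQ$ induces a natural map:
\begin{equation}\label{eq:orbits}
\Phi(M)_{hP}\rightarrow\bigoplus_j\ol M_j[2j].
\end{equation}

\begin{lemma}\label{lem:orbits}
If $M$ is concentrated in positive weights, then \eqref{eq:orbits} is an equivalence.
\end{lemma}
\begin{proof}
Both sides are exact and preserve colimits. So we may assume that $M$ is free on one generator of degree $0$ and weight $j\geq 1$. Then $\Phi(M)=T_{-j}$, and:
$$
H^*(T_{-j})=\bigoplus_{k\geq0}\big(\textstyle\bigwedge^kL\big)\,t^{-j-k}.
$$
The Pontryagin ring $H_*(P;\QQ)$ is the exterior algebra on $L=\pi_1(P)_\QQ$. An element $u\in L$ acts on $H^*(T)$ by a derivation $\partial_u$ of degree $-1$. This derivation kills the image of $\Lambda$, on which $P$ acts trivially. Since $c_1$ is additive on tensor products of line bundles, we have $\partial_u(t)=\pm u$. It follows that:
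$$
\partial_{u_1}\cdots\partial_{u_k}(t^{-j})=\pm\, j(j+1)\cdots(j+k-1)\;u_1\cdots u_k\;t^{-j-k}.
$$
The coefficient is nonzero because $j\geq1$. Hence $T_{-j}$ is the free $C_*(P;\QQ)$-module on $t^{-j}$. Its homotopy orbits are $\QQ\,t^{-j}$, which is the target of \eqref{eq:orbits}.
\end{proof}

\section{Products of dilogarithms}\label{sec:dilog}
The purpose of this section is the following result.

\begin{proposition}\label{prop:dilog}
The product $H^1(\ol A_2)\otimes H^1(\ol A_2)\rightarrow H^2(\ol A_4)$ is zero.
\end{proposition}

This is the cochain form of a fact due to Goncharov: modulo logarithms, the cobracket of $\mathrm{Li}_{3,1}$ is a wedge of two dilogarithms; see \cite{Go1,GR}. We give a direct proof in our setting. Polylogarithms will be specified by their residues, in the manner of Beilinson; compare \cite{HK}.

\subsubsection{}
Let $U$ be as in \S\ref{sec:facts}, and let $W$ be a vector space with a linear map to $\Oc(U)^\times_\QQ$. By (M1), this gives a canonical map $W[-1]\rightarrow A(U)_1$. We put:
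$$
A(U;W)=A(U)\otimes_{\Sym(W[-1])}\QQ.
$$
Concretely, we adjoin polynomial variables of degree $0$ and weight $1$ which are logarithms of the given units. This algebra is functorial in $(U,W)$, and $\ol A=A(\Spec F;L)$.

The Gysin sequence of a smooth closed subscheme $D\subset U$ of codimension $c$ is a sequence of $A(U)$-modules. So it induces cofiber sequences:
\begin{equation}\label{eq:gysin}
A(D;W)_{j-c}[-2c]\rightarrow A(U;W)_j\rightarrow A(U\smallsetminus D;W)_j.
\end{equation}
If $U$ is a split torus over $k_0$ and $W$ is its rational character group, then $A(U)=A(k_0)\otimes\Sym(W[-1])$. In that case $A(U;W)\simeq A(k_0)$.

\subsubsection{}
Let $x$ be the coordinate on $\GG_m$ over $k_0$, let $z$ be its logarithm, and put $X=\GG_m\smallsetminus\{1\}$. At the point $1$ we have $A(\{1\};\QQ x)=A(k_0)[z]$. By \eqref{eq:gysin} and (M4), for each $k\geq1$ there is a class:
$$
\ell_k\in H^1(A(X;\QQ x)_k)
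$$
with residue $z^{k-1}$ at $1$. We fix such classes. For a map $f$ to $X$ we write $\ell_k(f)$ for the pullback.

\begin{lemma}\label{lem:span}
The classes $\ell_2(a)$, for $a\in F\smallsetminus\{0,1\}$, span $H^1(\ol A_2)$.
\end{lemma}
\begin{proof}
For $U=\widehat\Delta^m$, write $\ol A(U)=A(U;\Oc(U)^\times_\QQ)$. By (M1), there is a natural cofiber sequence:
$$
\Sym^2(A(U)_1)\rightarrow A(U)_2\rightarrow\ol A(U)_2.
$$
By (M2), the complex $\ol A(U)_2$ lies in degrees $\leq1$, and there is an exact sequence:
$$
0\rightarrow H^1(U,\QQ(2))\rightarrow H^1(\ol A(U)_2)\xrightarrow{\ \delta\ }\textstyle\bigwedge^2\Oc(U)^\times_\QQ\rightarrow H^2(U,\QQ(2)).
$$
The functor $\Sym^2$ commutes with geometric realizations, so $\ol A(\widehat\Delta^\bullet)_2$ has zero realization by (M5). Taking cohomology in the top degree, we find that the following map is onto:
\begin{equation}\label{eq:faces}
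d_0-d_1:H^1(\ol A(\widehat\Delta^1)_2)\rightarrow H^1(\ol A_2).
\end{equation}

We claim that $\delta\ell_2(f)=\pm f\wedge(1-f)$. The coefficient of $z$ in $\ell_2$ is an element $g$ of $\Oc(X)^\times_\QQ/\QQ x$ whose product with $x$ vanishes in $H^2(X,\QQ(2))$. By the residue condition, $g=c(1-x)^{\pm1}$ with $c\in (k_0^\times)_\QQ$. The Steinberg relation gives $\{c,x\}=0$, and the residue at $0$ shows that $c$ is trivial. The claim follows by pullback.

Now let $\xi\in H^1(\ol A(\widehat\Delta^1)_2)$. By (M2) and the claim, $\xi$ is a linear combination of classes $\ell_2(f)$, with $f$ and $1-f$ units, plus an element of $H^1(\widehat\Delta^1,\QQ(2))$. The Gysin sequence, (M1) and homotopy invariance identify the last group with $H^1(F,\QQ(2))$, on which $d_0=d_1$. So the image of \eqref{eq:faces} is spanned by the differences $\ell_2(f(0))-\ell_2(f(1))$.
\end{proof}

\subsubsection{}
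Let $S=\GG_m^2$ over $k_0$, with coordinates $x,y$ and rational character group $W$. Put:
$$
f_1=x,\qquad f_2=y,\qquad f_3=x/y.
$$
Their logarithms $z_1,z_2,z_3$ satisfy $z_3=z_1-z_2$. The subtori $D_i=\{f_i=1\}$ meet pairwise transversally, and only at the origin $o$. Let $Y=S\smallsetminus(D_1\cup D_2\cup D_3)$.

\begin{lemma}\label{lem:product}
In $H^2(A(Y;W)_4)$, the class $\ell_2(x)\ell_2(y)$ is a sum of products which have a factor of weight one.
\end{lemma}
\begin{proof}
We have $A(S;W)\simeq A(k_0)$ and $A(o;W)=A(k_0)[z_1,z_2]$. By \eqref{eq:gysin} and (M4), it follows that $H^2(A(S\smallsetminus o;W))=0$. Hence the residue map is injective:
$$
H^2(A(Y;W)_4)\hookrightarrow\bigoplus_{i=1}^3H^1(A(D_i\smallsetminus o;W)_3).
$$
Taking a second residue at $o$, we attach to each class $\xi$ a triple $r(\xi)$ of quadratic forms in $z_1,z_2$.

Suppose that $r(\xi)=0$. Then the residue of $\xi$ along $D_i$ comes from $A(D_i;W)\simeq A(k_0)[z_i]$. By (M4), it has the form $c_i z_i^2+c_i'$, with $c_i\in H^1(k_0,\QQ(1))$ and $c_i'\in H^1(k_0,\QQ(3))$. The class $\ell_k(f_i)$ has residue $z_i^{k-1}$ along $D_i$ and no other residues. So, up to the signs of the terms:
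$$
\xi=\sum_i\big(\ell_3(f_i)\,c_i+\ell_1(f_i)\,c_i'\big).
$$
Every term here has a factor of weight one.

For $i\neq k$ and $a+b=4$, the triple $r(\ell_a(f_i)\ell_b(f_k))$ has the entry $z_i^{a-1}z_k^{b-1}$ in position $i$, the negative of this entry in position $k$, and zero in the remaining position. Now consider:
$$
\xi=\big(\ell_3(x)\ell_1(y)-2\ell_2(x)\ell_2(y)+\ell_1(x)\ell_3(y)\big)+\ell_1(y)\ell_3(x/y)+\ell_3(x/y)\ell_1(x).
$$
With $q=(z_1-z_2)^2=z_3^2$, we get:
$$
r(\xi)=(q,-q,0)+(0,q,-q)+(-q,0,q)=0.
$$
So $\xi$ is a sum of products which have a factor of weight one. The same is true of every term in its definition other than $-2\ell_2(x)\ell_2(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dilog}]
By Lemma~\ref{lem:span}, we must show that $\ell_2(a)\ell_2(b)=0$ for $a,b\in F\smallsetminus\{0,1\}$. If $a=b$, this holds because the class has odd degree. Otherwise $(a,b)$ is an $F$-point of $Y$, and it induces an algebra map $A(Y;W)\rightarrow\ol A$. Since $\ol A_1\simeq 0$, the result follows from Lemma~\ref{lem:product}.
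\end{proof}

\section{Proof of Main Theorems}\label{sec:proofs}
We first prove the two surjectivity statements. We then bound the cohomology of $\ol B$, and deduce Theorem~\ref{thm:2}.

\subsection{Surjectivity}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Forget the action of $P$ in Proposition~\ref{prop:section}. It says that the direct sum over $j\geq 1$ of the maps $\rho_j[2j]$ has a section. So each $\rho_j$ is surjective on cohomology. In weight zero there is nothing to prove.
\end{proof}

The next statement contains Theorem~\ref{thm:3}.

\begin{theorem}\label{thm:ses}
For all $n$ and $j$ there is a short exact sequence:
$$
0\rightarrow H^n(\ol N_j)\rightarrow H^n(\ol B_j)\rightarrow H^n(\ol A_j)\rightarrow0.
$$
Its first term vanishes for $n\leq2$.
\end{theorem}
\begin{proof}
Take homotopy orbits in Proposition~\ref{prop:section} and apply Lemma~\ref{lem:orbits}. We find that $\ol{B^+}\rightarrow\ol{A^+}$ is surjective on cohomology in each weight. Its fiber is $\ol N$, so $H^n(\ol N)\rightarrow H^n(\ol{B^+})$ is injective for all $n$.

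By Lemma~\ref{lem:filtrations}, the cofiber $\ol\QQ$ of $\ol{B^+}\rightarrow\ol B$ lies in degree $0$. So $H^n(\ol{B^+})=H^n(\ol B)$ for $n\geq2$. By the same lemma, $H^n(\ol N)=0$ for $n\leq2$. Hence $H^n(\ol N)\rightarrow H^n(\ol B)$ is injective for all $n$, and the long exact sequence of $\ol N\rightarrow\ol B\rightarrow\ol A$ breaks up as claimed.
\end{proof}

\subsection{Injectivity}

\begin{proposition}\label{prop:line}
We have $H^n(\ol B_j)=0$ if $n\geq3$ and $j\leq2n+1$, and also if $n=2$ and $j\leq4$.
\end{proposition}
\begin{proof}
Use the model of \S\ref{sec:Bbar}. A monomial of degree $n$ has at least $n$ factors, each of weight at least $2$. So there is no such monomial if $j<2n$. If $j=2n$ or $j=2n+1$, then it has exactly $n$ factors, all of degree $1$. These have weight $2$, except for one factor of weight $3$ when $j$ is odd. In the stated range, at least two factors have weight $2$.

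Generators of weight $2$ or $3$ are cocycles, since there are no decomposable elements in these weights. By Theorem~\ref{thm:ses}, the map $H^2(\ol B_4)\rightarrow H^2(\ol A_4)$ is injective. So Proposition~\ref{prop:dilog} shows that the product of two generators of weight $2$ and degree $1$ is a coboundary. Every monomial of degree $n$ and weight $j$ is therefore a coboundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Theorem~\ref{thm:1}, the kernel of $H^n(\rho_j)$ is $H^n(N_j)$. Suppose that this group is nonzero. Then $n\geq3$, since $\rho$ is high. By Lemma~\ref{lem:filtrations}(2), there is some $k\geq0$ with $H^m(\ol N_{j-k})\neq0$, where $m=n-k$. Theorem~\ref{thm:ses} gives $m\geq3$ and $H^m(\ol B_{j-k})\neq0$. Proposition~\ref{prop:line} then gives $j-k\geq2m+2$. Hence:
$$
j-n=(j-k)-m\geq m+2\geq5.
$$
So the kernel can be nonzero only for $3\leq n\leq j-5$. This range is empty for $j\leq7$.
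\end{proof}

\section{Applications and consequences}\label{sec:applications}

\subsection{Extensions of mixed Tate motives}
Through the identification of \eqref{eq:ext} with $H^n(\rho_j)$, Theorems~\ref{thm:1} and~\ref{thm:2} sharpen Theorem~\ref{thm:levine}.

\begin{corollary}
Suppose that $F$ satisfies Beilinson--Soul\'e vanishing. Then the map:
$$
\Ext^n_{\MT(F)}(\QQ,\QQ(j))\rightarrow H^n(F,\QQ(j))
$$
is always surjective, and it is bijective if $n\leq2$ or $n\geq j-4$. In particular, for $n\geq1$ every class in $H^n(F,\QQ(j))$ is a Yoneda product of $n$ extensions of mixed Tate motives.
\end{corollary}

\subsection{Goncharov's freeness conjecture}
Let $V^1$ and $V^{\leq0}$ be the spaces of generators of $\ol B$ of degree $1$ and of degree $\leq0$. Let $J$ be the ideal generated by $V^{\leq0}$. A decomposable monomial of degree $\leq1$ has a factor in $V^{\leq0}$, so $d(J)\subset J$. The quotient $\ol B/J=\Sym(V^1)$ is, by definition, the Chevalley--Eilenberg complex of $\Lc_{\geq2}(F)$.

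\begin{proof}[Proof of Corollary~\ref{cor:free}]
Filter $\ol B$ by the powers of $J$. The associated graded complex is $\Sym(V^1)\otimes\Sym(V^{\leq0})$. Its differential is the sum of the Chevalley--Eilenberg differential and of terms which lower the weight of the second factor. Filter again by that weight. Both filtrations are finite in each total weight. The final graded pieces are sums of copies of $\ol B/J$ tensored with lines of degree $\leq0$.

By hypothesis $\ol B/J$ lies in degrees $\leq2$, so $\ol B$ does too. Theorem~\ref{thm:ses} gives $\ol N\simeq0$. Hence $N\simeq0$ by Lemma~\ref{lem:filtrations}(2).
\end{proof}

\subsection{A vanishing line modulo units}
Our last statement involves only the motivic complexes of $F$. The freeness conjecture predicts that $\ol A$ has no cohomology in degrees $\geq2$. Theorem~\ref{thm:3} and Proposition~\ref{prop:line} prove this above a line of slope one half.

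\begin{corollary}
For every field $F$, the group $H^n\big((A\otimes_\Lambda\QQ)_j\big)$ vanishes if $n\geq3$ and $j\leq2n+1$, and also if $n=2$ and $j\leq4$.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{BH} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).
\bibitem{Bl} S.~Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986).
\bibitem{BK} S.~Bloch and I.~Kriz, \emph{Mixed Tate motives}, Ann. of Math. 140 (1994).
\bibitem{Bol} V.~Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree}, preprint (2024).
\bibitem{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).
\bibitem{BLLMM} C.~Boyer, H.~B.~Lawson, P.~Lima-Filho, B.~Mann and M.-L.~Michelsohn, \emph{Algebraic cycles and infinite loop spaces}, Invent. Math. 113 (1993).
\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.
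\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, Duke Math. J. (2025), arXiv:2005.05620.
\bibitem{Go1} A.~Goncharov, \emph{Polylogarithms and motivic Galois groups}, in Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem{Go2} A.~Goncharov, \emph{Explicit construction of characteristic classes}, Adv. Soviet Math. 16 (1993).
\bibitem{GR} A.~Goncharov and D.~Rudenko, \emph{Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\bibitem{HK} A.~Huber and G.~Kings, \emph{Polylogarithm for families of commutative group schemes}, J. Algebraic Geom. 27 (2018).
\bibitem{vdK} W.~van der Kallen, \emph{The $K_2$ of rings with many units}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).
\bibitem{KM} I.~Kriz and J.~P.~May, \emph{Operads, algebras, modules and motives}, Ast\'erisque 233 (1995).
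\bibitem{KRS} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{The Goncharov Lie coalgebra of a field}, preprint.
\bibitem{Le1} M.~Levine, \emph{Tate motives and the vanishing conjectures for algebraic $K$-theory}, in Algebraic $K$-theory and algebraic topology, Kluwer, 1993.
\bibitem{Le2} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
\bibitem{Le3} M.~Levine, \emph{Tate motives and the fundamental group}, in Cycles, motives and Shimura varieties, Tata Inst. Fund. Res., 2010.
\bibitem{MVW} C.~Mazza, V.~Voevodsky and C.~Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. 2, 2006.
\bibitem{Po} L.~Positselski, \emph{Mixed Artin--Tate motives with finite coefficients}, Mosc. Math. J. 11 (2011).
\bibitem{Qu} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972).
\bibitem{Re} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. 19 (2006).
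\bibitem{Ri} J.~Riou, \emph{Algebraic $K$-theory, $\mathbf{A}^1$-homotopy and Riemann--Roch theorems}, J. Topol. 3 (2010).
\bibitem{Su1} A.~Suslin, \emph{$K_3$ of a field, and the Bloch group}, Proc. Steklov Inst. Math. 183 (1991).
\bibitem{Su2} A.~Suslin, \emph{On the Grayson spectral sequence}, Proc. Steklov Inst. Math. 241 (2003).
\end{thebibliography}

\end{document}
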